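\documentclass{amsart}

\usepackage{amsmath, amssymb, mathrsfs}

\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}_k}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\Fr}{{\rm Fr}}
\newcommand{\Fl}{\mathbb{F}_\ell}
\newcommand{\Zl}{\mathbb{Z}_\ell}
\newcommand{\Qlb}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Zlb}{\overline{\mathbb{Z}}_\ell}
\newcommand{\Flb}{\overline{\mathbb{F}}_\ell}
\newcommand{\gh}{\hat{\mathfrak g}}
\newcommand{\cb}{\bar{\mathfrak c}}

\begin{document}

\title[Arthur parameters and vanishing central values]{On Arthur parameters with vanishing central values \\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\bf G$ be a split semisimple group over a global function field of any characteristic. We consider discrete Arthur parameters, with arbitrary ramification, that come from a Levi subgroup whose derived group is a product of special linear groups. We prove that such a parameter occurs in the discrete spectrum of $\bf G$ even when the relevant Langlands-Shahidi $L$-functions vanish at the center, provided that the constituents which vanish have infinite image and, if symplectic, root number $1$. For a maximal Levi subgroup this produces cusp forms of Saito-Kurokawa type, on classical groups and on exceptional groups up to ${\rm E}_8$. The forms are obtained from residues of Eisenstein series by congruences modulo infinitely many primes.
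\end{abstract}

\maketitle

\section*{Introduction}

We construct square-integrable automorphic representations with a prescribed Arthur parameter over a global function field $k$, in a situation where Eisenstein series fail to provide them. The construction is the same for all split semisimple groups, and it places no restriction on the characteristic or on the ramification.

The Langlands-Shahidi method extracts $L$-functions from Eisenstein series. In positive characteristic it is due to Lomel\'i, see \cite{L1} for Siegel Levi subgroups and \cite{L2} in general. Read backwards, it tells when an Eisenstein series has a residue. For a cuspidal representation $\pi$ of a maximal Levi subgroup, the constant term is governed by
\begin{equation*}
   \prod_i \dfrac{L(is,\pi,r_i)}{L(1+is,\pi,r_i)}.
\end{equation*}
A pole of $L(s,\pi,r_2)$ at $s=1$ thus gives a residual representation at $s=1/2$, unless $L(1/2,\pi,r_1)=0$. But central values play no part in Arthur's conjectures \cite{A1}; only root numbers do. When the root numbers are $1$ and the central value vanishes, the conjectures predict a cusp form with the Hecke eigenvalues of the missing residue.

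The prototype is the Saito-Kurokawa lifting to ${\rm PGSp}_4$ \cite{PS}. Over number fields, further non-tempered cusp forms have been built by theta correspondences \cite{GGJ,BHLS}, Fourier expansions \cite{Ik}, descent \cite{GRS} and, for the classical groups, the trace formula \cite{A2}. Each of these tools is tied to particular groups. Over function fields, the preprints \cite{O} go in the other direction and attach Arthur parameters to cusp forms. The closest result known to us is that of Gaitsgory, V. Lafforgue and Raskin \cite{GLR}. Using the geometric Langlands correspondence, they attach a line of ``algebraic discrete series'' to each everywhere unramified discrete parameter. We know of no earlier construction for a general group that allows both ramification and vanishing central values.

An Arthur parameter is a commuting pair $(\sigma,\theta)$, where $\sigma$ is a Galois representation with values in the dual group $\widehat G$ and $\theta:{\rm SL}_2\to\widehat G$. Write $\gh(1)$ for the subspace of the Lie algebra of $\widehat G$ on which $\theta({\rm diag}(t,t^{-1}))$ acts by $t$. In the example above, $\gh(1)$ is $r_1$. Our result is the following (see Theorem~6.4, and \S~1 for the definitions).

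\medskip

\noindent{\bf Theorem.} \emph{Let $\bf G$ be a split semisimple group over $k$, and let $\bf M$ be a proper Levi subgroup whose derived group is a product of special linear groups. Let $(\sigma,\theta)$ be a discrete Arthur parameter attached to $\bf M$. Suppose that each irreducible constituent $V$ of $\gh(1)$ with $L(1/2,V)=0$ has infinite image, and that $\varepsilon(1/2,V)=1$ if $V$ is symplectic. Then:}
\begin{itemize}
   \item[(i)] (Automorphy) \emph{there is an irreducible $\Pi\subset L^2({\bf G}(k)\backslash{\bf G}(\A))$ with Satake parameter $\sigma(\Fr_x)\,\theta({\rm diag}(q_x^{-1/2},q_x^{1/2}))$ at almost every place $x$;}
   \item[(ii)] (Cuspidality) \emph{if $\bf M$ is maximal and $L(1/2,\gh(1))=0$, then $\Pi$ can be taken to be cuspidal.}
\end{itemize}

\medskip

\noindent{\bf Remark:} \emph{This is a part of Arthur's conjecture and not the whole. We do not treat other Levi subgroups, or vanishing constituents with finite image, and we determine neither the ramified components of $\Pi$ nor its multiplicity. Some condition on root numbers is required by Arthur's multiplicity formula, already for ${\rm PGSp}_4$.}

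\medskip

The idea is to remove the zeros by a congruence. For infinitely many primes $\ell$, we find $\sigma'$ congruent to $\sigma$, ramified at one more place $v$, whose $L$-functions have the same poles at $s=1$ and no longer vanish at $s=1/2$. By L. Lafforgue's theorem \cite{Laf}, $\sigma'$ is automorphic on $\bf M$, and its Eisenstein series does have a residue. We reduce the residue modulo $\ell$ and remove $v$ from its level. Finally, square-integrability is encoded in a system of linear equations that does not depend on $\ell$. Having non-zero solutions modulo infinitely many primes, this system has one over $\mathbb C$.

The article is arranged as follows. In \S~1 we define the parameters and prove a vanishing lemma for root systems. In \S~2 we select the primes $\ell$ and compute some Galois cohomology; as in \cite{BHKT}, Larsen's theorem supplies large residual images.

The main new step is in \S~3. The auxiliary place is of the kind introduced by Taylor and Wiles \cite{TW}, and the use of congruences to shrink Selmer groups is familiar from \cite{BD}. The first order variation of the cohomology is a Bockstein pairing, as in the theory of heights \cite{N}. We express it through the Frobenius element at $v$ in a Heisenberg extension, and we use commutators to make it non-degenerate. One place then suffices, whatever the orders of vanishing.

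The local theory at $v$ occupies \S~4. Parahoric level is used to deal with repeated Frobenius eigenvalues, following an idea of Thorne \cite{Th}. In \S~5 we take residues when no central value vanishes. That section combines the Langlands-Shahidi formula for Whittaker coefficients with arguments known for Hecke algebras and for spherical Eisenstein series \cite{KL,HO,DHO,KO}. In \S~6 we return to characteristic zero, in the way that Khare did for forms of weight one \cite{Kh}, prove cuspidality, and give examples.

\section{Arthur parameters and their $L$-functions}

\subsection{Notation} Let $k$ be the function field of a smooth projective geometrically connected curve $X$ over $\mathbb F_q$, of characteristic $p$. For a non-empty finite set of places $S$, put $X_S=X-S$, let $\overline X_S$ be its base change to $\overline{\mathbb F}_q$, and let $\Gal_S=\pi_1(X_S)$. Frobenius elements $\Fr_x$ are geometric and correspond to uniformizers. Fix a prime $\ell_0\ne p$ and identify $\overline{\mathbb Q}_{\ell_0}$ with $\mathbb C$.

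Let $\bf G$ be a split semisimple group, with Borel subgroup ${\bf B}={\bf TU}$ and Weyl group $W$. Let ${\bf M}\supset{\bf T}$ be a proper Levi subgroup whose derived group is a product of special linear groups. Fix an embedding of $\bf M$ into $\widetilde{\bf M}=\prod_i{\rm GL}_{n_i}$ which identifies the derived groups; some $n_i$ may be $1$. Dually, there is a surjection $\prod_i{\rm GL}_{n_i}\to\widehat M$ whose kernel is a central torus.

Let $\widehat A$ be the connected center of $\widehat M$, and put $\mathfrak a^*=X^*({\bf M})\otimes\mathbb R=X_*(\widehat A)\otimes\mathbb R$. Each non-zero weight $\beta$ of $\widehat A$ on $\gh$ is a linear form on $\mathfrak a^*$, and we write $r_\beta$ for the representation of $\widehat M$ on its weight space. If $\bf M$ is maximal, the weights are $\pm i\alpha$ for a single $\alpha$, and the $r_i=r_{i\alpha}$ are the usual representations of the Langlands-Shahidi method.

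\subsection{Parameters} Let $\pi=\otimes\pi_i$ be a cuspidal automorphic representation of $\widetilde{\bf M}(\A)$ whose central character $\omega_\pi$ has finite order. Fix a non-trivial character $\psi$ of $k\backslash\A$, and fix $S$ outside which $\pi$ and $\psi$ are unramified. By \cite{Laf}, $\pi$ is tempered at every place and corresponds to a tuple $\tilde\sigma=(\sigma_i)$ of irreducible representations of $\Gal_S$, pure of weight $0$. Conversely, every tuple of irreducible representations with determinants of finite order arises in this way, compatibly with the local correspondence. Let $\sigma:\Gal_S\to\widehat M$ be the image of $\tilde\sigma$. By Tate's lifting theorem \cite[\S~6]{Se}, this accounts for all irreducible, finitely ramified $\sigma$ with finite image in the abelianization of $\widehat M$.

Let $H$ be the connected centralizer of $\sigma$ in $\widehat G$. It is reductive, and $\widehat A$ is a maximal torus of $H$ because the $\sigma_i$ are irreducible. Its root system $\Phi$ consists of the $\beta$ for which $r_\beta\circ\sigma$ has non-zero invariants, and these invariants form a line.

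A \emph{discrete Arthur parameter attached to $\bf M$} is a pair $(\sigma,\theta)$, with $\sigma$ as above and $\theta:{\rm SL}_2\to H$, whose centralizer in $\widehat G$ is finite. Fix one. Then $H$ is semisimple, and $\theta({\rm SL}_2)$ lies in no proper parabolic subgroup of $H$. After conjugating by $H$, the cocharacter $h(t)=\theta({\rm diag}(t,t^{-1}))$ has values in $\widehat A$. Put $\nu_0=h/2\in\mathfrak a^*$, so that
\begin{equation*}
   \gh(1)=\bigoplus_{\beta(\nu_0)=1/2}r_\beta\circ\sigma.
\end{equation*}
From now on we assume the hypothesis of the Theorem:
\begin{itemize}
   \item[(H)] each irreducible constituent $V$ of $\gh(1)$ with $L(1/2,V)=0$ has infinite image, and $\varepsilon(1/2,V)=1$ if $V$ is symplectic.
\end{itemize}

\subsection{Partial $L$-functions} Let $N$ be a semisimple representation of $\Gal_S$, pure of weight $0$. Then
\begin{equation*}
   L^S(s,N)=\dfrac{\det(1-q^{-s}\Fr\mid H^1_c(\overline X_S,N))}{\det(1-q^{-s}\Fr\mid H^2_c(\overline X_S,N))}.
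\end{equation*}
By \cite{D}, the weights on $H^1_c$ are integers $\le1$, and $H^2_c$ has weight $2$. So the only possible zero on the positive real axis is $s=1/2$. The only possible pole there is $s=1$, and its order is the dimension of the invariants of $N$. These orders do not depend on $S$. If $N$ is self-dual, the order at $1/2$ is even exactly when $\varepsilon(1/2,N)=1$.

\subsection{A vanishing lemma} For a parabolic subgroup ${\bf P}'$ with Levi $\bf M$, let $\Phi_{P'}$ be the corresponding positive system of $\Phi$, and put
\begin{equation*}
   c_{P'}(\nu)=\prod_{\beta\in\Phi_{P'}}\dfrac{\beta(\nu)-1}{\beta(\nu)},\qquad\nu\in\mathfrak a^*_{\mathbb C}.
\end{equation*}
Let $\Phi_0=\{\beta\in\Phi\mid\beta(\nu_0)=0\}$, let $W_0$ be its Weyl group, and let $D$ be the product of a positive system of $\Phi_0$. Then $Dc_{P'}$ is holomorphic at $\nu_0$. Since anti-invariant functions are divisible by $D$, the sum
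\begin{equation}\label{sym}
   \sum_{w\in W_0}c_{P'}(w\nu)F(w\nu)
\end{equation}
is holomorphic at $\nu_0$ whenever $F$ is.

\medskip

\noindent{\bf Lemma.} \emph{If \eqref{sym} is non-zero at $\nu_0$ for some $F$, then $\langle\nu_0,\xi\rangle<0$ for every $\xi\ne0$ in the closed chamber of ${\bf P}'$.}

\medskip

\noindent{\it Proof.} The argument is modeled on \cite{KL}. The function $Dc_{P'}$ is divisible by
\begin{equation*}
   {\rm eu}(\nu)=\prod_{\beta\in\Phi_{P'},\ \beta(\nu_0)=1}\beta(\nu-\nu_0).
\end{equation*}
So the assumption implies that $\rm eu$ is not in the ideal generated by the $W_0$-invariant polynomials vanishing at $\nu_0$.

Let $H(0)$ be the centralizer of $h$ in $H$, and let $\mathfrak h(2)$ be the weight $2$ space of $h$ in ${\rm Lie}\,H$. It contains the nilpotent element $e$ defined by $\theta$. Let $B^-$ be the Borel subgroup of $H$ with roots $-\Phi_{P'}$, and let $\mathfrak n^-$ be its nilradical. In Borel's presentation of the cohomology of $H(0)/(H(0)\cap B^-)$, the class $\pm{\rm eu}$ is the top Chern class of the homogeneous bundle with fiber $\mathfrak h(2)/(\mathfrak h(2)\cap\mathfrak n^-)$. It is non-zero, so the section defined by $e$ has a zero. After conjugating $\theta$ by $H(0)$, we may therefore assume that $e\in\mathfrak n^-$.

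Now $e$ kills the $B^-$-highest vector of each non-trivial irreducible representation of $H$, so this vector has $h$-weight $\ge0$. If the weight were $0$, then $\theta({\rm SL}_2)$ would fix the vector and lie in a proper parabolic subgroup. Hence $-h$ is a combination, with strictly positive coefficients, of the simple coroots of $\Phi_{P'}$. These coroots span $\mathfrak a^*$, and a $W$-invariant inner product shows that they are positive multiples of roots of the center of $\bf M$ in ${\bf P}'$. \qed

\section{Reduction modulo $\ell$}

\subsection{Companions} The Zariski closure of the image of $\tilde\sigma$ has semisimple identity component \cite[1.3]{D}. Hence the irreducible constituents of the $\sigma_i$, $\sigma_i\otimes\sigma_i^\vee$ and $r_\beta\circ\sigma$ have determinants of finite order. Call this finite set of constituents $\mathscr V$. By \cite[VII.6]{Laf}, \cite{C1} and \cite[Theorem~1.4]{C2}, there is a finite Galois extension $E\subset\mathbb C$ of $\mathbb Q$ with the following properties. For each finite place $\lambda\nmid p$, every member of $\mathscr V$ has an absolutely irreducible companion over $E_\lambda$. Moreover, the connected monodromy group of the companion of $\tilde\sigma$, with its tautological representation, comes from one split semisimple group and one representation over $E$. The number of connected components is bounded independently of $\lambda$ \cite[6.14]{LP}. We enlarge $E$ so that it contains $q^{1/2}$ and the values of $\omega_\pi$.

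The decomposition of $r_\beta\circ\sigma$ and the conditions in (H) are determined by Frobenius polynomials. So they pass to the companions, for which we keep the same names.

\subsection{The primes $\ell$} Let $\ell$ split completely in $E$, and fix $\lambda:E\to\mathbb Q_\ell$. ``Large'' will mean larger than a bound depending only on the data of \S~1.

Apply Larsen's theorem \cite[Theorem~3.17]{Lar} to the sum of the companions at all places above $\ell$. Outside a set of $\ell$ of density zero, the image of $\tilde\sigma$ contains the image of $\mathcal G^{\rm sc}(\Zl)$, where $\mathcal G^{\rm sc}$ is a Chevalley model of the simply connected cover of the connected monodromy group. Being compact, the image of $\tilde\sigma$ then fixes the corresponding vertex of the building. So the monodromy group has a smooth model $\mathcal G$ over $\Zl$, whose identity component $\mathcal G^0$ is split semisimple, and
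\begin{equation*}
   \tilde\sigma:\Gal_S\to\mathcal G(\Zl)
\end{equation*}
meets every component. Let $\bar\sigma$ be the reduction of $\tilde\sigma$, and let $\mathfrak c={\rm Lie}\,\mathcal G$. In each representation $N$ of the monodromy group we choose a $\mathcal G$-stable lattice, with reduction $\overline N$.

Let $N$ be $\mathfrak c$, a member of $\mathscr V$, the dual of one of these, or a tensor product of two such. The weights of $N$ are bounded. So for large $\ell$ the module $\overline N$ is a direct sum of simple Weyl modules for $\mathcal G^{\rm sc}$, which remain absolutely simple and distinct under $\mathcal G^{\rm sc}(\Fl)$ \cite{J}. The image of this perfect group has bounded index in $\mathcal G(\Fl)$ and lies in $\bar\sigma(\pi_1(\overline X_S))$. It follows that:
\begin{itemize}
   \item[(R)] $\overline N$ is semisimple, and its invariants and coinvariants, under $\Gal_S$ and under $\pi_1(\overline X_S)$, have the same dimensions as those of $N$.
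\end{itemize}
In particular, the members of $\mathscr V$ have absolutely irreducible and pairwise non-isomorphic reductions, and a self-dual member keeps its sign.

Let $\omega:\Gal_S\to\Zl^\times$ be the character $\Fr_x\mapsto q_x^{-1/2}$, and let $\bar\omega$ be its reduction. The bounded index gives an even integer $d>0$, independent of $\ell$, such that $\ker\bar\sigma$ contains an element of degree $d$. We also require that $q^{d/2}$ have even order in $\Fl^\times$. This holds for the primes that split completely in $E(\mu_{2^a})$ and modulo which $q^{d/2}$ is not a $2^a$-th power; for $a$ large, they have positive density.

Let $\mathscr L$ be the resulting infinite set of primes. For large $\ell\in\mathscr L$,
\begin{equation}\label{scalars}
   -1\in\bar\omega(\ker\bar\sigma),\qquad\bar\omega^2(\ker\bar\sigma)\ne\{1\}.
\end{equation}
For a constituent $V$ of $\gh(1)$, put $\mathsf V=\overline V\otimes\bar\omega$ and $\mathsf V^*=\mathsf V^\vee(1)=\overline V^\vee\otimes\bar\omega$. Notice that $V^\vee$ is a constituent too, since $\gh(1)\simeq\gh(-1)\simeq\gh(1)^\vee$. We use local and global duality \cite{Mi} freely.

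\subsection{Lemma} \emph{Let $\ell\in\mathscr L$ be large and let $V$ be a constituent of $\gh(1)$.}
\begin{itemize}
   \item[(a)] \emph{$H^i(X_S,\cb)$ and $H^i_c(X_S,\cb^\vee(1))$ vanish for all $i$.}
   \item[(b)] \emph{$H^i(k_x,\mathsf V)=0$ for $x\in S$ and all $i$. The groups $H^i_c(X_S,\mathsf V)=H^i(X_S,\mathsf V)$ vanish for $i\ne1,2$, and for $i=1,2$ they have the same dimension $n_V=n_{V^\vee}$.}
   \item[(c)] \emph{$n_V=0$ if $L(1/2,V)\ne0$, and $n_V$ is even if $V$ is symplectic.}
\end{itemize}

\medskip

\noindent{\it Proof.} For $N$ as in (R), the geometric $H^0_c$ vanishes and $H^2_c$ is torsion free. So $H^1_c(\overline X_S,\overline N)$ is the reduction of a lattice in $H^1_c(\overline X_S,N)$. Its Frobenius polynomial is the reduction of the numerator of $L^S(s,N)$. This numerator belongs to a finite set of polynomials over $E$ that does not depend on $\ell$; note that $\mathfrak c$ is a sum of members of $\mathscr V$. By \S~1.3, $q$ is not a Frobenius eigenvalue in characteristic zero. Hence $\Fr-1$ is invertible on $H^1_c(\overline X_S,\overline N(1))$ for large $\ell$.

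For $N=\mathfrak c^\vee$ the geometric $H^2_c$ vanishes. This gives the second assertion of (a), and the first is its dual.

For $N=V\otimes V$ we get $H^1_c(X_S,\mathsf V\otimes\mathsf V)=0$, while $H^0(X_S,\mathsf V\otimes\mathsf V)=0$ by \eqref{scalars}. The exact sequence for compact supports gives $H^0(k_x,\mathsf V\otimes\mathsf V)=0$ for $x\in S$, and so $H^0(k_x,\mathsf V)=0$. The same holds for $\mathsf V^*$. Part (b) now follows from duality and the vanishing of the local and global Euler characteristics.

Let $\mathcal H$ be the generalized eigenspace of $\Fr$ on $H^1_c(\overline X_S,\mathsf V)$ for the eigenvalue $1$. For large $\ell$, its dimension is the order of $L(s,V)$ at $1/2$, and $n_V=\dim\mathcal H^{\Fr}$. By the local vanishing in (b), $\mathcal H$ maps isomorphically onto the corresponding subspace of $H^1(\overline X_S,\mathsf V)$. If $V$ is symplectic, Poincar\'e duality therefore makes $\mathcal H$ a non-degenerate quadratic space, of even dimension by (H). A unipotent isometry has an even number of Jordan blocks of even size, so $n_V\equiv\dim\mathcal H\pmod2$. \qed

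\section{On central values and congruences}

Let $\mathcal T$ be a split maximal torus of $\mathcal G^0$. Choose a cocharacter $y$ of $\mathcal T$ which lifts to $\mathcal G^{\rm sc}$ and pairs non-trivially with every non-zero weight of $\mathcal T$ on $\gh$. These weights include the roots of $\mathcal G^0$. By \S~2.1, the pairings can be bounded independently of $\ell$. Let $u$ generate $\Fl^\times$, let $\zeta$ be a primitive $\ell$-th root of unity, and put $\mathcal O=\Zl[\zeta]$ and $\varpi=\zeta-1$. Extend $\lambda$ to an isomorphism $\mathbb C\simeq\Qlb$.

\subsection{Theorem} \emph{For every large $\ell\in\mathscr L$ there are a place $v\notin S$ with $q_v\equiv1\bmod\ell$ and, with $S'=S\cup\{v\}$, a lift $\tilde\sigma':\Gal_{S'}\to\mathcal G(\mathcal O)$ of $\bar\sigma$ such that:}
\begin{itemize}
   \item[(i)] \emph{$\tilde\sigma'$ is tame at $v$ and maps a decomposition group into $\mathcal T(\mathcal O)$; a generator $\tau$ of tame inertia maps to $y(\zeta)$, and $\bar\sigma(\Fr_v)=y(u)$;}
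   \item[(ii)] \emph{$L(1/2,V\circ\tilde\sigma')\ne0$ for every constituent $V$ of $\gh(1)$, viewed as a representation of $\mathcal G$.}
\end{itemize}

\medskip

The proof takes up the rest of this section. Until \S~3.4, let $v\notin S$ be any place whose Frobenius element $g\in\Gal_S$ satisfies
\begin{equation}\label{frob}
   \bar\sigma(g)=y(u),\qquad\bar\omega(g)=-1.
\end{equation}
Then $q_v\equiv1\bmod\ell$. For large $\ell$, the fixed space of $y(u)$ in $\cb$ is $\bar{\mathfrak t}={\rm Lie}\,\mathcal T_{\Fl}$. The eigenvalues of $g$ on $\mathsf V$ are of the form $-u^m$ with $m$ bounded, so none equals $1$. Hence $\mathsf V$ has no cohomology over $k_v$, and
\begin{equation}\label{same}
   H^i_c(X_{S'},\mathsf V)=H^i(X_{S'},\mathsf V)=H^i(X_S,\mathsf V).
\end{equation}

\subsection{The lift} Lemma~2.3(a) and excision give isomorphisms
\begin{equation*}
   H^1(X_{S'},\cb)\simeq H^1(k_v,\cb)/H^1_{\rm ur}(k_v,\cb),\qquad H^2(X_{S'},\cb)\simeq H^2(k_v,\cb).
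\end{equation*}
Suppose that we have a lift modulo $\varpi^n$ satisfying (i). Its restriction to the decomposition group lifts modulo $\varpi^{n+1}$ in the same form, because $\zeta^{q_v}=\zeta$. By the second isomorphism, a global lift exists. By the first, it can be chosen to differ from the local lift by an unramified class. Such a class comes from $H^1_{\rm ur}(k_v,\bar{\mathfrak t})$. So the global lift satisfies (i), after conjugation by an element that is trivial modulo $\varpi^n$. In the limit we obtain $\tilde\sigma'$.

Since $\mathcal O/\varpi^2$ is an $\Fl$-algebra, we can write $\tilde\sigma'\equiv(1+\varpi\kappa)\bar\sigma\bmod\varpi^2$, where $\kappa$ is a cocycle with values in $\cb$. The element $Y=\kappa(\tau)\in\bar{\mathfrak t}$ is the derivative of $y$.

\subsection{The Bockstein pairing} By \eqref{same} and Lemma~2.3(b), the cohomology of $X_{S'}$ with compact supports and coefficients in the lattice of $(V\circ\tilde\sigma')\otimes\omega$ is computed by a complex $\mathcal O^{n_V}\to\mathcal O^{n_V}$ whose differential is divisible by $\varpi$. After division by $\varpi$, the differential reduces to the Bockstein map
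\begin{equation}\label{bock}
   H^1(X_{S'},\mathsf V)\to H^2(X_{S'},\mathsf V),\qquad a\mapsto\kappa\cup a.
\end{equation}
If \eqref{bock} is bijective, the complex is acyclic after inverting $\ell$. Then $\Fr$ has no eigenvalue $1$ on the geometric cohomology, and $L(1/2,V\circ\tilde\sigma')\ne0$. The functional equation gives the same for $V^\vee$. It is thus enough to treat one $V$ from each dual pair with $n_V>0$. By (H) and Lemma~2.3(c), such a $V$ has infinite image, so $Y$ acts non-trivially on $\mathsf V$.

Choose spaces of cocycles $Z(\mathsf V)$ and $Z(\mathsf V^*)$ on $\Gal_S$ which map isomorphically onto $H^1$. If $V$ is self-dual, identify $\mathsf V^*$ with $\mathsf V$ and use the same space twice. We form cup products using
\begin{equation*}
   m:\mathsf V^*\otimes\mathsf V\to\cb^\vee(1),\qquad m(e',e)(C)=\langle e',Ce\rangle.
\end{equation*}
A compactly supported cochain on $X_S$ is a tuple $(z,(z_x)_{x\in S})$ of a global cochain and local cochains of one degree less. Its differential is $(dz,(z|_x-dz_x))$.

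Let $a\in Z(\mathsf V)$ and $b\in Z(\mathsf V^*)$. Lift $b$ to a compactly supported cocycle $(b,(b_x))$. By Lemma~2.3(a), we can solve
\begin{equation}\label{eta}
   (b\cup a,(b_x\cup a))=d(\eta,(\eta_x)).
\end{equation}
Choose $\eta=\eta_{a,b}$ bilinear in $a$ and $b$. \emph{It does not depend on $v$.} It is a locally constant function on $\Gal_S$, and
\begin{equation}\label{heis}
   \eta(g_1g_2)=\eta(g_1)+g_1\eta(g_2)-m(b(g_1),g_1a(g_2)).
\end{equation}
For $g\in\Gal_S$ define the bilinear form
\begin{equation*}
   B_g(a,b)=\eta_{a,b}(g)(Y).
\end{equation*}

\noindent{\bf Lemma.} \emph{Suppose that $g=\Fr_v$ satisfies \eqref{frob} and that $a(g)=b(g)=0$ for all $a$ and $b$. If $B_g$ is non-degenerate, then \eqref{bock} is bijective.}

\medskip

\noindent{\it Proof.} The cocycles $a$ and $b$ vanish on the decomposition group at $v$, so $\eta|_v$ is an unramified cocycle. Extend the cochains in \eqref{eta} to $X_{S'}$ by setting $b_v=0$ and $\eta_v=0$. The difference of the two sides then has a single non-zero component, namely $-\eta|_v$ at $v$. Thus $b\cup a\in H^2_c(X_{S'},\cb^\vee(1))$ is the boundary of the local class $-\eta|_v$. It follows that the duality pairing of $b$ with $\kappa\cup a$ equals $\pm{\rm inv}_v(\eta|_v\cup\kappa|_v)$. Since $\eta|_v$ is unramified, this is $\eta(g)(\kappa(\tau))=B_g(a,b)$, up to a non-zero factor independent of $a$ and $b$. \qed

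\subsection{Choice of the place} Let $\mathcal N=\ker\bar\sigma\cap\ker\bar\omega$. The cocycles restrict to homomorphisms on $\mathcal N$. Consider the equivariant evaluation map
\begin{equation}\label{eval}
   \mathcal N\to\bigoplus_{\mathsf U}{\rm Hom}(Z(\mathsf U),\mathsf U),
\end{equation}
where $\mathsf U$ runs over the distinct modules $\mathsf V$, $\mathsf V^*$ under consideration. It is surjective. Indeed, these modules are absolutely irreducible over $\Fl$ and pairwise non-isomorphic, so otherwise some non-zero $a\in Z(\mathsf U)$ would vanish on $\mathcal N$. But $H^1(\Gal_S/\mathcal N,\mathsf U)=0$, since by \eqref{scalars} a central element acts by $-1$.

The element $y(u)$ lies in $\bar\sigma(\pi_1(\overline X_S))$. Together with \eqref{scalars}, this gives an element $g$ satisfying \eqref{frob}. By the surjectivity of \eqref{eval}, we can multiply $g$ by an element of $\mathcal N$ so that all the cocycles vanish at $g$.

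These conditions persist when $g$ is replaced by $\gamma g$, where $\gamma=nn'n^{-1}n'^{-1}$ with $n,n'\in\mathcal N$. Applying \eqref{heis} to $nn'=\gamma n'n$ and to $\gamma g$ gives
\begin{equation}\label{var}
   B_{\gamma g}(a,b)-B_g(a,b)=\langle b(n'),Ya(n)\rangle-\langle b(n),Ya(n')\rangle.
\end{equation}
Fix $V$, and choose $e\in\mathsf V$, $e'\in\mathsf V^*$ with $\langle e',Ye\rangle=1$. Let $\xi$ and $\xi'$ be linear forms on $Z(\mathsf V)$ and $Z(\mathsf V^*)$. Choose $n$ and $n'$ whose images under \eqref{eval} are $\xi\otimes e$ and $\xi'\otimes e'$, with all other components zero. The forms attached to the other constituents do not change. For $V$ itself, \eqref{var} equals
\begin{equation*}
   \left\{\begin{array}{ll}
   \xi(a)\xi'(b)&\text{if $V$ is not self-dual,}\\
   \xi(a)\xi'(b)+\xi'(a)\xi(b)&\text{if $V$ is orthogonal,}\\
   \xi(a)\xi'(b)-\xi'(a)\xi(b)&\text{if $V$ is symplectic.}
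   \end{array}\right.
\end{equation*}
By repeating this step, we can add to $B_g$ any bilinear, any symmetric, or any alternating form, respectively. Each of these spaces contains a non-degenerate form $B$; in the last case this is because $n_V$ is even. The polynomial $\det(B_g+tB)$ has degree $n_V$, which is bounded and hence less than $\ell$. So it is non-zero for some $t\in\Fl$.

Treating each $V$ in turn, we reach an element $g$ for which all the forms $B_g$ are non-degenerate. The conditions imposed on $g$ are open. By Chebotarev's theorem, they hold for some Frobenius element $\Fr_v$. This proves Theorem~3.1. \qed

\subsection{The congruent cusp form} The components $\sigma_i'$ of $\tilde\sigma'$ are irreducible, because their reductions are. They have the same determinants as the $\sigma_i$, because characters of $\mathcal G$ factor through its component group. They have the same Swan conductors at $S$, because these depend only on the reduction. Let $\pi'$ be the corresponding cuspidal representation of $\widetilde{\bf M}(\A)$. The invariants of $r_\beta\circ\tilde\sigma'$ contain those of $\mathcal G$, and by (R) they are no larger. Thus:
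\begin{itemize}
   \item[(P)] $\pi'$ is tempered, $\omega_{\pi'}=\omega_\pi$, and $L^{S'}(s,\pi',r_\beta)$ has a pole at $s=1$ exactly when $\beta\in\Phi$; these poles are simple; and $L^{S'}(1/2,\pi',r_\beta)\ne0$ if $\beta(\nu_0)=1/2$.
\end{itemize}

\section{Principal series}

\subsection{} In this section $\ell\in\mathscr L$ is large and we work over $k_v$. Conjugate $\mathcal T$ into the diagonal torus, and view $y$ as an element of $X_*(\widehat T)=X^*({\bf T})$. It lies in a finite set independent of $\ell$. Choose a Borel subgroup ${\bf B}_v={\bf TU}_v$ for which $y$ is dominant. Let ${\bf P}_L={\bf LN}_L\supset{\bf B}_v$ be the parabolic subgroup defined by $y$. Then $y$ extends to a character of ${\bf P}_L$, and its stabilizer in $W$ is $W_L$.

By Theorem~3.1(i), the restriction of $\pi'_v$ to ${\bf M}(k_v)$ is the principal series of a unitary character $\mu$ of ${\bf T}(k_v)$ with the following properties:
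\begin{itemize}
   \item on ${\bf T}(\mathcal O_v)$ we have $\mu=\chi_0\circ y$, where $\chi_0$ is a character of $\mathbb F_{q_v}^\times$ of order $\ell$;
   \item $\mu\circ\alpha^\vee=1$ for every root $\alpha$ of $\bf L$, by the choice of $y$;
   \item $\mu(z(\varpi_v))$ reduces to $u^{\langle y,z\rangle}$ for $z\in X_*({\bf T})$.
\end{itemize}
Let $\mu_0$ be the twist of $\mu$ by the unramified character defined by $\nu_0$. Let $\mathcal P\subset{\bf G}(\mathcal O_v)$ be the inverse image of ${\bf P}_L(\mathbb F_{q_v})$. Call a vector \emph{special} if $\mathcal P$ acts on it by $\chi_0\circ y$.

\subsection{Lemma} \emph{Let ${\bf B}'\supset{\bf T}$ be a Borel subgroup.}
\begin{itemize}
   \item[(a)] \emph{The special vectors of ${\rm ind}_{B'}^G(\mu_0)$ form a line.}
   \item[(b)] \emph{If $\alpha$ is simple for ${\bf B}'$ and $\langle\nu_0,\alpha^\vee\rangle>0$, the intertwining operator attached to $\alpha$ is non-zero on this line.}
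   \item[(c)] \emph{The principal series of $\mu$ is irreducible for every Levi subgroup containing $\bf T$.}
\end{itemize}

\medskip

\noindent{\it Proof.} The double coset $B'w\mathcal P$ supports a special vector exactly when $wy\equiv y\bmod\ell$. For large $\ell$ this means $w\in W_L$, which proves (a). If $\alpha$ is not a root of $\bf L$, then $\mu\circ\alpha^\vee$ is ramified and the operator is invertible. If $\alpha$ is a root of $\bf L$, the special vector is spherical for the rank one subgroup. Its value at $1$ is then multiplied by $(1-q_v^{-1-s})/(1-q_v^{-s})$, where $s=\langle\nu_0,\alpha^\vee\rangle$. This proves (b). In (c), the stabilizer of $\mu$ is the stabilizer of $y$. It is generated by reflections in roots with $\mu\circ\alpha^\vee=1$, so the $R$-group is trivial \cite{Si}. \qed

\subsection{Lemma} \emph{Let $I$ be the Iwahori subgroup defined by ${\bf B}_v$, and let $I_1$ be its pro-$p$ radical. Let $\mathcal U$ be a finite multiple of the irreducible subquotient of ${\rm ind}_{B_v}^G(\mu_0)$ which contains the special line, viewed over $\Qlb$. Let $\mathcal U_0\subset\mathcal U$ be a ${\bf G}(k_v)$-stable $\Zlb$-submodule such that $\mathcal U_0^{I_1}$ is generated by a basis of $\mathcal U^{I_1}$. Then $\overline{\mathcal U}=\mathcal U_0\otimes\Flb$ has a non-zero vector fixed by ${\bf G}(\mathcal O_v)$.}

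\medskip

\noindent{\it Proof.} Identify $z\in X_*({\bf T})$ with $z(\varpi_v)$, and write $U_0={\bf U}_v(\mathcal O_v)$. For dominant $z\in2X_*({\bf T})$, consider the commuting operators
\begin{equation*}
   T_z=\sum_{n\in U_0/zU_0z^{-1}}nz
\end{equation*}
on the $I_1$-fixed vectors. By the theory of Jacquet modules \cite{Ca}, their joint eigenvalues are among the $\delta_{B_v}^{-1/2}(z)(w\mu_0)(z)$, $w\in W$. Since $z$ is even and $q_v\equiv1$, these reduce to $u^{\langle wy,z\rangle}$. We call this the weight $wy$. For large $\ell$, distinct elements $wy$ give distinct weights.

Let $\varphi\in\mathcal U_0$ be a special vector with reduction $\bar\varphi\ne0$. Let $z_0$ be twice the sum of the coroots of ${\bf N}_L$. It is central in $\bf L$, so $T_{z_0}$ preserves special vectors, by the Iwahori factorization of $\mathcal P$. Evaluation at $1$ in ${\rm ind}_{B_v}^G(\mu_0)$ shows that it acts on them by $\delta_{B_v}^{-1/2}(z_0)\mu_0(z_0)$. Hence, for large $\ell$, a generalized weight $wy$ can occur in $\bar\varphi$ only if $\langle y-wy,z_0\rangle=0$. In that case $y-wy$ is a sum of roots of $\bf L$, so it is orthogonal to $y$. As $y$ and $wy$ have the same length, $wy=y$. Thus $\bar\varphi$ has generalized weight $y$.

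Now $\chi_0$ reduces to the trivial character, so $\bar\varphi$ is fixed by $\mathcal P\supset I$. Since $q_v\equiv1$, the Iwahori-Hecke algebra over $\Flb$ is the group algebra of $X_*({\bf T})\rtimes W$, with $T_z$ acting as $z$. Therefore
\begin{equation*}
   \sum_{g\in{\bf G}(\mathcal O_v)/I}g\bar\varphi=\sum_{w\in W}T_w\bar\varphi=|W_L|\sum_{w\in W/W_L}T_w\bar\varphi.
\end{equation*}
The terms of the last sum are non-zero and have distinct generalized weights, and $\ell\nmid|W_L|$. So the left hand side is the required vector. \qed

\section{Residues of Eisenstein series}

\subsection{Equations for square-integrability} Fix an id\`ele $t$ with $|t|>1$. For each standard maximal parabolic subgroup ${\bf Q}={\bf M}_Q{\bf N}_Q$, fix a non-zero dominant cocharacter $\xi_Q$ of the center of ${\bf M}_Q$, and put $z_Q=\xi_Q(t)$. Define the monic polynomial
\begin{equation*}
   R_Q(Z)=\prod_w\left(Z-\delta_Q^{1/2}(z_Q)\,\omega_\pi(w^{-1}z_Qw)\,|t|^{\langle w\nu_0,\xi_Q\rangle}\right)^{|\Phi|+1},
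\end{equation*}
where $w$ runs over the elements of $W$ with $w{\bf M}w^{-1}\subset{\bf M}_Q$ and $\langle w\nu_0,\xi_Q\rangle<0$. Its coefficients lie in $\mathfrak o=\mathcal O_E[1/p]$, and it does not depend on $\ell$.

Let $\Lambda$ be an $\mathfrak o$-algebra and let $\mathcal K$ be a compact open subgroup of ${\bf G}(\A)$. The constant terms $\varphi_Q$ of a function $\varphi:{\bf G}(k)\backslash{\bf G}(\A)/\mathcal K\to\Lambda$ are defined, as they only involve division by powers of $p$. Let $\mathscr A(\mathcal K,\Lambda)$ be the module of those $\varphi$ for which
\begin{equation}\label{rec}
   R_Q(z_Q)\varphi_Q=0\quad\text{for every }{\bf Q},
\end{equation}
where $(z_Q\varphi_Q)(g)=\varphi_Q(z_Qg)$. Equations \eqref{rec} are stable under right translation.

\subsection{Lemma} \emph{There is a finite set $\Omega\subset{\bf G}(\A)$, depending on $\mathcal K$, such that each value of $\varphi\in\mathscr A(\mathcal K,\Lambda)$ is a linear combination of its values on $\Omega$, with coefficients in $\mathfrak o$ that do not depend on $\varphi$ or $\Lambda$. The elements of $\mathscr A(\mathcal K,\mathbb C)$ are square-integrable automorphic forms.}

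\medskip

\noindent{\it Proof.} For a simple root $\alpha$, let $|\alpha(g)|$ be defined by the Iwasawa decomposition. By reduction theory, it is enough to consider the $g$ with $|\alpha(g)|\ge c$ for all $\alpha$, for some $c>0$. Let $\alpha_Q$ be the simple root in ${\bf N}_Q$. There is a $C>c$ such that, for these $g$, the inequality $|\alpha_Q(g)|>C$ implies ${\bf N}_Q(\A)g\subset{\bf G}(k)g\mathcal K$, and hence $\varphi(g)=\varphi_Q(g)$ \cite[I.2.7]{MW}. If $|\alpha_Q(g)|>C|\alpha_Q(z_Q)|^{\deg R_Q}$, then \eqref{rec} expresses $\varphi(g)$ through the values $\varphi(z_Q^{-j}g)$, $1\le j\le\deg R_Q$. At these points $|\alpha_Q|$ is smaller and the other $|\alpha|$ are unchanged. By induction we reach a region where all the $|\alpha|$ are bounded, and it meets finitely many double cosets.

In particular, each $\varphi\in\mathscr A(\mathcal K,\mathbb C)$ generates an admissible representation, so it is an automorphic form. By \eqref{rec}, its cuspidal exponents along a standard parabolic subgroup are negative on $\xi_Q$ for each $\bf Q$ containing that subgroup. This is Langlands' criterion \cite[I.4.11]{MW}. \qed

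\medskip

Choose a parabolic subgroup $\bf P$ with Levi $\bf M$ for which $\nu_0$ is dominant. Let ${\rm I}(\nu)$ be the representation of ${\bf G}(\A)$ unitarily induced from $\bf P$ by the restriction of $\pi'$ to ${\bf M}(\A)$, twisted by $\nu$.

\subsection{Proposition} \emph{There is an irreducible space $\Pi'$ of square-integrable automorphic forms which satisfy \eqref{rec}, such that $\Pi'$ is a subquotient of ${\rm I}(\nu_0)$, is unramified outside $S'$, and has a non-zero special vector at $v$.}

\medskip

\noindent{\it Proof.} Let $f=\otimes f_x$ be a flat section of ${\rm I}(\nu)$, spherical outside $S'$ and special at $v$. Restricting cusp forms from $\widetilde{\bf M}$ to $\bf M$, we obtain an Eisenstein series $E(f,\nu)$. The cuspidal components of its constant terms are sums of Weyl translates of the functions ${\rm M}_{P'|P}(\nu)f$, where ${\bf P}'$ has Levi $\bf M$ and ${\rm M}_{P'|P}$ is the global intertwining operator \cite[II.1.7]{MW}.

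\emph{Holomorphy.} We claim that
\begin{equation*}
   {\rm N}_{P'|P}(\nu)=c_P(\nu)\,c_{P'}(\nu)^{-1}\,{\rm M}_{P'|P}(\nu)
\end{equation*}
is holomorphic at $\nu_0$. Factor it along a minimal gallery. Each factor is a function of one variable, attached to a ray of weights $\beta$ with $\beta(\nu_0)\ge0$. It is an intertwining operator multiplied by $(\beta(\nu)-1)/(\beta(\nu)+1)$ for the $\beta\in\Phi$ on that ray. If $\beta(\nu_0)=0$, the operator is holomorphic because we are on the unitary axis \cite[IV.3.11--12]{MW}. If $\beta(\nu_0)>0$, the formula of Gindikin and Karpelevi\v c writes it as
\begin{equation}\label{GK}
   \prod_\beta\dfrac{L^{S'}(\beta(\nu),\pi',r_\beta)}{L^{S'}(1+\beta(\nu),\pi',r_\beta)}\ \bigotimes_{x\in S'}{\rm A}_x(\nu).
\end{equation}
The local operators ${\rm A}_x$ are holomorphic since $\pi'$ is tempered \cite[IV.2.1]{W}. By (P) and \S~1.3, the only possible pole is cancelled by $\beta(\nu)-1$. This proves the claim.

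It follows that $Dc_PE(f,\cdot)$ is holomorphic at $\nu_0$, because its constant terms are \cite[I.4.10]{MW}. As in \eqref{sym}, we can define
\begin{equation*}
   \varphi=\left.\sum_{w\in W_0}c_P(w\nu)E(f,w\nu)\right|_{\nu=\nu_0}.
\end{equation*}
It is a derivative of $Dc_PE(f,\cdot)$ at $\nu_0$, of order $|\Phi_0|/2$.

\emph{Exponents.} The cuspidal components of the constant terms of $\varphi$ are sums of Weyl translates of the values at $\nu_0$ of \eqref{sym}, with $F(\nu)={\rm N}_{P'|P}(\nu)f$. Consider the translate by $w\in W$ of such a term, where $w{\bf P}'w^{-1}\subset{\bf Q}$. The cocharacter $w^{-1}\xi_Q$ lies in the closed chamber of ${\bf P}'$. By Lemma~1.4, the term vanishes unless $\langle w\nu_0,\xi_Q\rangle<0$. In that case it is killed by the factor of $R_Q(z_Q)$ indexed by $w$. Thus $R_Q(z_Q)\varphi_Q$ has no non-zero cuspidal component, so it vanishes \cite[I.3.7]{MW}. Hence $\varphi$ satisfies \eqref{rec}.

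\emph{Non-vanishing.} Let ${\bf P}_0={\bf M}_0{\bf N}_0\supset{\bf P}$ be the parabolic subgroup defined by $\nu_0$, and put ${\bf P}''=({\bf P}\cap{\bf M}_0)\overline{\bf N}_0$. The constant term of $E(f,\nu)$ along the opposite subgroup $\overline{\bf P}_0$ is a sum of Eisenstein series on ${\bf M}_0$, with central exponents the projections of certain $w\nu$. The projection of $w\nu_0$ equals $\nu_0$ only if $w\nu_0=\nu_0$, that is, only if $w\in W_{M_0}$. So just one summand has real central exponent $\nu_0$ at $\nu=\nu_0$, namely
\begin{equation*}
   E^{M_0}({\rm M}_{P''|P}(\nu)f,\nu),
\end{equation*}
and its contribution to $\varphi$ cannot be cancelled by the others. By the unfolding which underlies the Langlands-Shahidi method and the Casselman-Shalika formula (\cite[Chapter~7]{Sh}, \cite[\S~5]{L1}, \cite{CS}), its Whittaker coefficient on ${\bf M}_0$, at $g\in\prod_{x\in S'}{\bf G}(k_x)$, is
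\begin{equation}\label{whit}
   \dfrac{\prod_{\beta(\nu_0)>0}L^{S'}(\beta(\nu),\pi',r_\beta)}{\prod_{\beta>0}L^{S'}(1+\beta(\nu),\pi',r_\beta)}\ \prod_{x\in S'}W_x(\nu,g_x).
\end{equation}
Here $\beta>0$ refers to $\bf P$, and $W_x$ is the Jacquet integral for ${\bf M}_0$ applied to the image of $f_x$ under the local operator from $\bf P$ to ${\bf P}''$.

Each $W_x$ is holomorphic at $\nu_0$. For $x\in S$, sections supported in $P_0\overline N_0$ are sent to sections with arbitrary restriction to $M_0$, so we can choose $f_x$ with $W_x(\nu_0,1)\ne0$. At $v$, parts (b) and (c) of Lemma~4.2 show that $W_v(\nu_0,\cdot)\ne0$. By (P) and \S~1.3, the quotient of $L$-functions in \eqref{whit} has, near $\nu_0$, simple poles along $\beta(\nu)=1$ and simple zeros along $\beta(\nu)=0$ for $\beta\in\Phi_P$, and no others. So its product with $c_P$ is holomorphic and non-zero at $\nu_0$. Summing over $W_0$ multiplies this value by $|W_0|$. Hence $\varphi\ne0$.

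By Lemma~5.2, $\varphi$ generates a finite direct sum of irreducible square-integrable representations. They are subquotients of ${\rm I}(\nu_0)$, because $\varphi$ is a derivative of a holomorphic family of Eisenstein series. Take for $\Pi'$ any summand. \qed

\section{The discrete spectrum}

\subsection{Return to characteristic zero} For each large $\ell\in\mathscr L$ we now have a place $v$, a representation $\pi'$, and the representation $\Pi'$ of Proposition~5.3. Let $x\in S$. By the equality of Swan conductors in \S~3.5, $\pi'_x$ lies in a finite set of Bernstein components independent of $\ell$, and hence so does $\Pi'_x$. So there is a compact open subgroup $\mathcal K_x$, independent of $\ell$, which fixes a non-zero vector of $\Pi'_x$ \cite{B}. Put $\mathcal K_x={\bf G}(\mathcal O_x)$ for $x\notin S$, and $\mathcal K=\prod_x\mathcal K_x$.

Let $\mathcal U$ be the space of forms in $\Pi'$ fixed by $\prod_{x\ne v}\mathcal K_x$, viewed as functions with values in $\Qlb$. Let $\mathcal U_0$ consist of those with values in $\Zlb$. By Lemma~5.2, integrality can be tested on a finite set at each level. Hence $\mathcal U_0$ satisfies the hypothesis of Lemma~4.3, and $\mathcal U_0\otimes\Flb$ embeds into the space of functions with values in $\Flb$. Lemma~4.3 gives
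\begin{equation*}
   0\ne\bar\varphi_\ell\in\mathscr A(\mathcal K,\Flb).
\end{equation*}

For $x\notin S$, let $\Theta_x$ be the character of the integral spherical Hecke algebra with Satake parameter $\sigma(\Fr_x)h(q_x^{-1/2})$. Its values are polynomials over $\mathbb Z[q^{\pm1/2}]$ in the coefficients of the Frobenius polynomials of the $\sigma_i$ and the inverses of their determinants, so they lie in $\mathfrak o$. The Hecke eigenvalues of $\Pi'$ are given by the same polynomials for the $\sigma'_i$. So at each $x\notin S'$ the function $\bar\varphi_\ell$ is an eigenfunction for the reduction of $\Theta_x$.

Let $\Sigma$ be a finite set of places outside $S$. Take the free $\mathfrak o$-module on ${\bf G}(k)\backslash{\bf G}(\A)/\mathcal K$, and let $\mathscr M_\Sigma$ be its quotient by the relations which express \eqref{rec} and the Hecke equations for $\Theta_x$, $x\in\Sigma$. By the proof of Lemma~5.2, $\mathscr M_\Sigma$ is finitely generated. Since $q_v>\ell$, we have $v\notin\Sigma$ for all but finitely many $\ell$, and then $\bar\varphi_\ell$ is a non-zero homomorphism $\mathscr M_\Sigma\to\Flb$. So $\mathscr M_\Sigma$ is supported at infinitely many primes of $\mathfrak o$, and therefore
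\begin{equation*}
   {\rm Hom}_{\mathfrak o}(\mathscr M_\Sigma,\mathbb C)\ne0.
\end{equation*}
As $\Sigma$ grows, these are decreasing subspaces of the finite dimensional space $\mathscr A(\mathcal K,\mathbb C)$. Their intersection is non-zero, and it consists of square-integrable forms with eigenvalues $\Theta_x$ for all $x\notin S$. Let $\Pi$ be an irreducible summand of the representation that they generate. Its forms satisfy \eqref{rec}.

\subsection{Cuspidality} Suppose that $\bf M$ is maximal and $L(1/2,\gh(1))=0$. We may take $\bf P$ standard. Then $\Phi=\{\pm i\alpha\}$ with $i\alpha(h)=2$. As $\alpha(h)$ is an integer and $\gh(1)\ne0$, we have $i=2$ and $\gh(1)=r_1\circ\sigma$. The Weyl group of $H$ shows that $\bf P$ is self-associate. So $R_Q=1$ for ${\bf Q}\ne{\bf P}$, and the constant terms of $\Pi$ vanish along all proper standard parabolic subgroups other than $\bf P$.

Suppose that $\Pi$ is not cuspidal. By \eqref{rec} and Langlands' description of the discrete spectrum \cite[IV.3.11, V.3.13]{MW}, it is then a quotient of the representation induced from some unitary cuspidal $\pi''$ on ${\bf M}(\A)$, twisted by $\nu_0$, and the intertwining operator of $\pi''$ has a pole at $\nu_0$. By \cite{LS}, $\pi''$ occurs in the restriction of a cuspidal representation of $\widetilde{\bf M}(\A)$, so it is tempered.

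At almost all places, the Satake parameters of $\pi''$ and $\pi$ become conjugate under $W$ after twisting by $\nu_0$. Taking absolute values shows that the conjugating element fixes $\nu_0$, so it lies in $W_M$. Thus $\pi''$ and $\pi$ have the same partial $L$-functions. In \eqref{GK}, written for $\pi''$, the simple pole coming from $r_2$ is cancelled by the zero coming from $r_1$. So the intertwining operator is holomorphic at $\nu_0$, a contradiction. Hence $\Pi$ is cuspidal.

\subsection{Examples} For maximal $\bf M$, a parameter with $\gh(1)=r_1\circ\sigma$ exists exactly when $L(s,\pi,r_2)$ has a pole at $s=1$. For the Siegel Levi subgroup of ${\rm Sp}_{2n}$ studied in \cite{L1}, $r_1$ is the standard representation and $r_2$ is the exterior square. Up to twist, other cases are $r_1={\rm Sym}^3$ of ${\rm GL}_2$ in ${\rm G}_2$, $r_1=\wedge^3$ of ${\rm GL}_6$ in simply connected ${\rm E}_6$, and $r_1=\wedge^3$ of ${\rm GL}_8$ in ${\rm E}_8$.

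In these three exceptional cases, the hypotheses of part (ii) below can be met in every characteristic. Let $\rho$ be the weight zero representation, with values in ${\rm SL}_2$, of an elliptic curve over $k$ with multiplicative reduction at a place $x_0$. Let $\sigma$ be its composite with the principal ${\rm SL}_2$ of $\widehat M$. Then $r_2\circ\sigma$ has an invariant line, and the constituents of $r_1\circ\sigma$ are odd symmetric powers of $\rho$. Choose two distinct quadratic characters which are unramified and non-trivial at $x_0$, and trivial at the other bad places. Twisting by either one changes the root number of each odd symmetric power, and twisting by their product does not. Over the biquadratic extension that they define, each constituent therefore vanishes at $1/2$ to even positive order, and it still has infinite image.

Sections 6.1 and 6.2 complete the proof of the following theorem.

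\subsection{Theorem} \emph{Let $\bf G$ be a split semisimple group over a global function field $k$, and let $\bf M$ be a proper Levi subgroup whose derived group is a product of special linear groups. Let $(\sigma,\theta)$ be a discrete Arthur parameter attached to $\bf M$ which satisfies {\rm (H)}, and let $S$ be as in \S~1.2. Then:}
\begin{itemize}
   \item[(i)] (Automorphy) \emph{there is an irreducible $\Pi\subset L^2({\bf G}(k)\backslash{\bf G}(\A))$ which is unramified at every $x\notin S$, with Satake parameter $\sigma(\Fr_x)\,\theta({\rm diag}(q_x^{-1/2},q_x^{1/2}))$;}
   \item[(ii)] (Cuspidality) \emph{if $\bf M$ is maximal and $L(1/2,\gh(1))=0$, then $\Pi$ can be taken to be cuspidal.}
\end{itemize}

\end{document}
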